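\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\inv{^{-1}}
\newcommand\fg{\mathfrak g}
\newcommand\ff{\mathfrak f}
\newcommand\fr{\mathfrak r}
\newcommand\fs{\mathfrak s}
\newcommand\fc{\mathfrak c}
\newcommand\fd{\mathfrak d}
\newcommand\cJ{\mathcal J}
\newcommand\cB{\mathcal B}

\begin{document}

\title[Rigid Structures and Algebraic Actions]{Invariant rigid structures and algebraicity of higher rank actions}
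\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the smooth actions of higher rank semisimple Lie groups and their lattices on compact
manifolds which preserve both a rigid $A$-structure and an absolutely continuous probability measure.
If such an action has a dense orbit, it is an affine action on a compact homogeneous space, modulo a
compact group. In general it is the quotient of a bundle of affine actions by a compact group, and
every such quotient occurs. This proves the conjecture of Gromov and Zimmer for $A$-structures, with
no hypothesis of dimension, analyticity, hyperbolicity or ergodicity.

In particular, for these actions the open dense set in Gromov's local homogeneity theorem is the whole
manifold. It also follows that no surgery on an ergodic affine action yields a new action with an
invariant rigid $A$-structure. Benveniste and Fisher had proved this for blow-ups.
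\end{abstract}
\maketitle

\section{Introduction}

Throughout this article $G$ is a connected semisimple Lie group with finite center, each of whose
simple factors has real rank at least two, and $\Delta$ is either $G$ or a lattice $\Gamma<G$.
A conjecture of Gromov and Zimmer \cite{Gr,Z2} predicts that a volume preserving action of $\Delta$ on a
compact manifold is of algebraic origin as soon as it leaves a rigid geometric structure invariant;
see also \cite{F1,F2}. Some hypothesis beyond the volume is needed, since Katok and Lewis \cite{KL} and
Benveniste \cite{Be} built non-algebraic actions by blowing up closed orbits of affine ones.
Benveniste and Fisher \cite{BF} showed, by a computation in the coordinates of the blow-up, that
these examples preserve no rigid $A$-structure.

Here we prove the conjecture. Suppose that $\Delta$ acts smoothly on a compact connected manifold $M$,
preserving a rigid $A$-structure and a probability measure which is not singular with respect to
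Lebesgue measure. If there is a dense orbit, we show that $M$ is a double coset space
$K\backslash F/\Lambda$, with $F$ a Lie group, $\Lambda$ a cocompact lattice and $K$ compact, and that
the action is affine. Without a dense orbit one has to allow bundles of affine actions, and we show
that nothing else appears. The precise statement is Theorem \ref{theorem:main}. It contains the
nonexistence results of \cite{BF} for these groups, whether or not the example preserves a volume form.

Global classifications have so far needed further assumptions. Actions preserving a connection and
a volume in low dimensions were studied by Zimmer, Feres \cite{Fe}, Goetze \cite{Go} and Zeghib
\cite{Ze}, the last of whom treats lattices in $SL_n(\R)$ in dimension at most $n+1$. Under hyperbolicity
assumptions there are the theorems of Goetze and Spatzier \cite{GS}, of Damjanovi\'c, Spatzier, Vinhage
and Xu \cite{DSVX}, and of Lee and Maldonado \cite{LM}. For a general rigid structure and an action
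with a dense orbit, Gromov \cite{Gr} gives local homogeneity on an open dense set.

The closest recent work is that of Rodriguez Hertz and Wang. In \cite{RW1} they show that a real analytic
lattice action with an ergodic volume is conjugate to an affine one on an open set of full measure, and
they describe an extension to other invariant measures. In \cite{RW2} they classify the analytic
actions of lattices in $SL_n(\R)$ on $n$-manifolds. They need no geometric structure, and the
Katok--Lewis examples show that in their generality the open set can be proper. Our theorem is about
$C^\infty$ actions and about the whole manifold. We do not use their results, although both arguments
pass through a framing of a bundle of frames whose brackets are made constant by the Borel density
theorem.

We outline the proof for an ergodic volume. Cocycle superrigidity gives a representation $\pi$ of $G$
and a probability measure $\mu$ on a frame bundle $P$ of $M$, invariant under the action of $\Delta$
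twisted by $\pi$. The rigid structure gives a framing of $P$ near the support of $\mu$, on which
$\Delta$ acts linearly. We prove that Ratner's theorem holds on any manifold with such a framing,
complete or not, by adapting Einsiedler's proof \cite{Ei}. So $\mu$ is the Haar measure on a closed,
locally homogeneous submanifold of $P$, which projects onto an open set $W\subset M$. The idea of
combining superrigidity with Ratner's theorem on a bundle is Zimmer's \cite{Z3}.

It remains to see that $W=M$. As in \cite{BF}, we follow Killing fields towards the boundary of $W$.
They satisfy a linear differential equation whose coefficients are smooth on all of $M$. This gives
a lower bound for the $\mu$-measure of unit balls in $P$, uniformly along any path of finite length in $W$.
Since $\mu$ is finite, the frames cannot escape to infinity along such a path, and so the path cannot
leave $W$. When the volume is not ergodic the measure $\mu$ varies along the path, and we use
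property $(T)$ to control it.

\section{Actions}
\label{section:actions}

Manifolds are second countable and have no boundary, and actions are $C^\infty$. Let $G_0$ be the
group of real points of the simply connected algebraic group with the Lie algebra $\fg$ of $G$.
Replacing $G$ by a finite cover, and $\Gamma$ by its preimage, we assume that $G$ covers $G_0$.
A \emph{module} is a finite dimensional real representation $V$ of $G$. We write $V=V^G\oplus V_+$,
where $V_+$ is the sum of the nontrivial irreducible submodules. An \emph{ergodic measure} is an ergodic
$\Delta$-invariant Borel probability measure. Part (2) of the next lemma is the Borel density theorem in
Furstenberg's form \cite{Fu}.

\begin{lemma}
\label{lemma:borel}
Let $Z$ be the set of real points of a smooth variety with an algebraic action of $G_0$.
\begin{enumerate}
\item Each $G$-fixed point has an invariant open neighborhood which embeds equivariantly in a module.
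\item Each $\Delta$-invariant probability measure on $Z$ is carried by the $G$-fixed points. Hence an
equivariant measurable map from an ergodic probability preserving $\Delta$-space to $Z$ is almost
everywhere equal to one $G$-fixed point.
\end{enumerate}
\end{lemma}

\begin{proof}
By Sumihiro's theorem \cite{Su}, $Z$ is covered by invariant open sets, each of which embeds equivariantly
in the projective space of a complex representation. For (1), take the affine chart given by an invariant
linear form which is nonzero at the fixed point. For (2), averaging over $G/\Gamma$ reduces us to
$\Delta=G$. A recurrent point of a unipotent flow on projective space is fixed, and finitely many
unipotent one parameter subgroups generate $G$.
\end{proof}

\begin{definition}
A \emph{framed $\Delta$-manifold} is a manifold $X$ with an action of $\Delta$, a module $V$, and a linear
map $v\mapsto\hat v$ from $V$ to vector fields which trivializes $TX$ and satisfies
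$\gamma_*\hat v=\widehat{\gamma v}$ for $\gamma\in\Delta$. We call the fields $\hat v$ \emph{constant}.
A density is \emph{constant} if it is constant in this trivialization.

A \emph{homogeneous $\Delta$-manifold} is a compact framed $\Delta$-manifold $Y$ whose constant fields
form a Lie algebra $\ff$, and on which the normalized constant density is ergodic.
\end{definition}

Such a $Y$ has finitely many components. Each is of the form $F/\Lambda$, where $F$ is the simply connected
group with Lie algebra $\ff$ and $\Lambda$ is a cocompact lattice. A diffeomorphism which preserves the
space of constant fields is \emph{affine}: on each component it is induced by an automorphism of $F$ followed
by a translation. Thus $\Delta$ acts affinely. By Lemma \ref{lemma:borel}, every diffeomorphism of $Y$ commuting
with $\Delta$ is affine, and every $\Delta$-invariant vector field is constant.

\begin{definition}
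An action of $\Delta$ on a compact manifold $M$ is \emph{algebraic} if there are a compact Lie group $K$,
a principal $K$-bundle $\hat M\to M$ to which the action lifts, commuting with $K$, and a $K$-equivariant
fiber bundle $\hat M\to B$ with the following property. There is a homogeneous $\Delta$-manifold $Y$ such
that, over each small open set $U\subset B$, the bundle is $\Delta$-equivariantly isomorphic to $Y\times U$,
with $\Delta$ acting trivially on $U$.
\end{definition}

\noindent{\bf Examples}
\begin{enumerate}
\item If $H$ is a simple Lie group containing $G$ and $\Lambda<H$ is a cocompact lattice, then $H/\Lambda$ is
homogeneous. So is $\mathbb T^n$, for $n\ge3$ and $\Gamma$ of finite index in $SL_n(\Z)$.
\item The action of $SL_n(\Z)$ on $(\R^n\otimes\R^2)/(\Z^n\otimes\Z^2)$ commutes with $SL_2(\Z)$. Any
homomorphism $\pi_1(B)\to SL_2(\Z)$ therefore gives an algebraic action on a torus bundle over a compact
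manifold $B$. So $B$ is arbitrary, and the bundle need not be a product.
\end{enumerate}

We can now state the result. Rigid $A$-structures are recalled in the next section.

\begin{theorem}
\label{theorem:main}
For a smooth action of $\Delta$ on a compact connected manifold $M$, the following are equivalent.
\begin{enumerate}
\item The action preserves a rigid $A$-structure and a probability measure which is not singular with
respect to Lebesgue measure.
\item The action is algebraic.
\item The action preserves a torsion free affine connection and a smooth positive density.
\end{enumerate}
Suppose that these conditions hold, and that there is either a dense orbit or an absolutely continuous ergodic
measure. Then $M$ is equivariantly diffeomorphic to $Y/K$, where $Y$ is a homogeneous $\Delta$-manifold and
$K$ is a compact group of affine maps which acts freely and commutes with $\Delta$. Moreover, every invariant
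rigid $A$-structure is locally homogeneous on all of $M$.
\end{theorem}

\section{Geometric Structures}
\label{section:structures}

Let $n=\dim M$. Let $F^kM$ be the bundle of $k$-jets at $0$ of local diffeomorphisms $\R^n\to M$, and let $D^k$ be
its structure group. The Lie algebra of $D^k$ is $\fd^k=S^1\oplus\dots\oplus S^k$, where $S^j$ is the space of
homogeneous polynomial vector fields of degree $j$ on $\R^n$. We regard $GL_n(\R)$ as a subgroup of $D^k$.

An \emph{$A$-structure} of order $r$ is a smooth equivariant map from $F^rM$ to a smooth real algebraic variety with
an algebraic action of $D^r$. Taking jets gives, for each $k\ge r$, its prolongation $\Phi:F^kM\to Z$, which is an
$A$-structure of order $k$. Our convention is $\Phi(pb)=b\inv\Phi(p)$. The stabilizer of $\Phi(p)$ in $D^k$ is the group
of infinitesimal isometries of order $k$ at the base point of $p$. The structure is \emph{rigid} if, for some $k$, this
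group always injects into $D^{k-1}$; see \cite{Gr} or \cite[Section 3]{BF}. An affine connection is an example.

Until the end of section \ref{section:boundary} we fix a $\Delta$-invariant rigid $A$-structure and such a $k$, and we
put $P=F^kM$. Rigidity implies that
\begin{equation}
\label{rigid}
S^k\to T_zZ,\quad b\mapsto b\cdot z,\qquad\text{is injective for every } z\in\Phi(P).
\end{equation}
We draw two consequences. Both are versions of facts in \cite{Gr}; see also \cite{Am,CQ}.

A vector field $\xi$ on an open subset of $M$ has a natural lift $\tilde\xi$ to $P$. The rule
$j^k_x\xi\mapsto\tilde\xi(p)$ identifies $TP$ with the pull back of $J^kTM$. We call $\xi$ a \emph{Killing field} if
$d\Phi(\tilde\xi)=0$.

\begin{lemma}
\label{lemma:killing}
There is a smooth linear connection $\nabla$ on $J^kTM$, defined over all of $M$, such that $j^k\xi$ is parallel
for every local Killing field $\xi$.
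\end{lemma}

\begin{proof}
The equation $d\Phi(\tilde\xi)=0$ is linear of order $k$, and its symbol is injective by (\ref{rigid}). So in a
coordinate chart the derivatives of $\xi$ of order $k$ are linear combinations of those of lower order, with smooth
coefficients independent of $\xi$. Differentiating once more expresses the first derivatives of $j^k\xi$ linearly in
terms of $j^k\xi$. This gives $\nabla$ locally, and we patch by a partition of unity.
\end{proof}

Given a representation $\pi:G\to GL_n(\R)$, the \emph{twisted action} of $\Delta$ on $P$ is
$$\gamma\cdot p=\gamma_*(p)\,\pi(\gamma)\inv .$$
It commutes with the right action of the centralizer $C$ of $\pi(G)$ in $D^k$, and
$\Phi(\gamma\cdot p)=\pi(\gamma)\Phi(p)$. We regard $V=\R^n\oplus\fd^k$ as a module through $\pi$. The Lie algebra of $C$
is $\fc=(\fd^k)^G$.

The $(k+1)$-jet of a local diffeomorphism $f:\R^n\to M$ determines an isomorphism $V\to T_pP$, where $p=j^k_0f$. On $\fd^k$
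it is given by the fundamental vector fields, and on $\R^n$ by
$$H(u)=\frac{d}{dt}\Big|_{t=0}\,j^k_0\big(f(tu+\cdot)\big).$$
Its inverse, followed by the projection to $\R^n\oplus\fd^{k-1}$, depends only on $p$. This is the \emph{canonical form}
$\vartheta$ of $P$. A $D^k$-invariant vector field which preserves $\vartheta$ is a natural lift \cite{Ko}.

\begin{lemma}
\label{lemma:framing}
Let $z\in\Phi(P)$ be fixed by $\pi(G)$. Then $z$ has a $G$-invariant open neighborhood $Z_0$ such that
$X=\Phi\inv(Z_0)$, with the twisted action, is a framed $\Delta$-manifold with module $V$. The framing at each $p\in X$
is determined by a $(k+1)$-jet above $p$.
\end{lemma}

\begin{proof}
Embed an invariant neighborhood of $z$ in a module $E$. For $z'$ in this neighborhood define
$$\alpha_{z'}:S^{k+1}\to\Hom(\R^n,E),\qquad \alpha_{z'}(\nu)(u)=(\partial_u\nu)\cdot z'.$$
The map $z'\mapsto\alpha_{z'}$ is $G$-equivariant, and $\alpha_z$ is injective by (\ref{rigid}). Choose a $G$-equivariant
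left inverse $\beta$ of $\alpha_z$, and let $Z_0$ be the set where $\beta\alpha_{z'}$ is invertible.

The $(k+1)$-jets above $p\in X$ are permuted simply transitively by $S^{k+1}$. Acting by $\nu$ adds to $H(u)$ the fundamental
vector of $\partial_u\nu$, and so changes $d\Phi\circ H$ by $\pm\alpha_{\Phi(p)}(\nu)$. Hence exactly one of these jets satisfies
$\beta(d\Phi\circ H)=0$, and it depends smoothly on $p$. This condition is preserved by isometries and by right translation by
$\pi(G)$. The resulting framing is therefore equivariant.
\end{proof}

\section{A Version of Ratner's Theorem}
\label{section:ratner}

In this section $X$ is any framed $\Delta$-manifold with module $V$. The constant fields need not be complete, and need not
form a Lie algebra. We write $xe^v$ for the time one map of $\hat v$, where it is defined. Thus
$\gamma(xe^v)=(\gamma x)e^{\gamma v}$. For an ergodic measure $\mu$ put
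$$\ff_\mu=\Big\{v\in V:\int\hat v\psi\,d\mu=0\text{ for all }\psi\in C_c^\infty(X)\Big\}.$$
This is the set of $v$ whose local flow preserves $\mu$. It is a $\Delta$-invariant subspace, and hence a submodule.

For homogeneous spaces the following theorem is a case of Ratner's \cite{Ra}. The proof follows Einsiedler \cite{Ei}.

\begin{theorem}
\label{theorem:ratner}
Let $\mu$ be an ergodic measure on $X$. Then $Y=\supp\mu$ is a closed embedded submanifold with finitely many components.
The fields $\hat v$, $v\in\ff_\mu$, restrict to a framing of $Y$, these restrictions form a Lie algebra, and $\mu$ is a
constant density on $Y$.
\end{theorem}

We first fix some notation for the case $\Delta=G$. Choose a Euclidean norm on $V$, and unipotent one parameter subgroups
$u^1,\dots,u^l$ which generate $G$ and project nontrivially to every simple factor. By Moore's theorem \cite{Z1}, each $u^i$
is ergodic for every ergodic measure. Put $\eta=1/(8l)$. The first of the following facts comes from the maximal ergodic theorem.
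The second holds because $u^i_tr$ is a polynomial in $t$ of bounded degree.
\begin{enumerate}
\item[(a)] If an invariant probability measure gives $\Omega$ mass greater than $1-\eta$, then there is a set
$\Omega'\subset\Omega$ of positive measure such that, for all $x\in\Omega'$, all $i$ and all $T>0$, we have $u^i_tx\in\Omega$ for
at least three quarters of the $t\in[0,T]$.
\item[(b)] There is $\lambda\in(0,1)$ with the following property. Let $r\in V$ satisfy $|r|<\epsilon$, suppose that $u=u^i$
does not fix $r$, and let $T$ be the first positive time with $|u_Tr|=\epsilon$. Then
$\lambda\epsilon\le|u_tr|\le\epsilon$ for more than half of the $t\in[0,T]$, and $\frac{d}{dt}u_tr=O(\epsilon/T)$ on $[0,T]$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{theorem:ratner}]
Assume first that $\Delta=G$. Write $\ff=\ff_\mu$, and let $\fr$ be a complementary submodule.

The brackets of the constant fields define a continuous equivariant map $X\to\Hom(\Lambda^2V,V)$. By Lemma \ref{lemma:borel} it is
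constant on $Y$. A bracket of fields preserving $\mu$ preserves $\mu$, so $\ff$ is closed under the resulting bracket. The closed set $Y$
is invariant under the local flows of $\ff$. By the orbit theorem of Stefan and Sussmann, their orbits in $Y$ are immersed submanifolds.
By the Frobenius theorem, applied on each orbit, these submanifolds are framed by $\ff$. We call them leaves.

For $x\in Y$, the map $\Theta(r,v)=xe^re^v$ is a chart on a small product of balls in $\fr\times\ff$. In this chart $Y$ is a union of
plaques $\{r=\mathrm{const}\}$, which are open in leaves. Disintegrate $\mu$ along the plaques, over a measure $\tau$ on $\fr$. Almost
every conditional measure is invariant under the local flows of $\ff$, and is therefore smooth.

We claim that some plaque has positive measure. Suppose not. Choose a compact set $\Omega\subset Y$ with $\mu(\Omega)>1-\eta$, all of
whose points are generic for $\mu$, for each $u^i$ and all test functions in $C_c(X)$. Let $\Omega'$ be as in (a).

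Suppose that $x$ and $xe^w$ lie in $\Omega$ and that some $u^i$ fixes $w$. Comparing the ergodic averages at these two points gives
$\int\psi(ye^w)\,d\mu(y)=\int\psi\,d\mu$ for every continuous $\psi$ with compact support in the image of $e^w$. If this happened for
nonzero $w_j\in\fr$ tending to $0$, then any limit of $w_j/|w_j|$ would lie in $\ff\cap\fr$, which is impossible. So there is $\epsilon>0$
such that $xe^w$ is defined for $x\in\Omega$ and $|w|\le\epsilon$, and
\begin{equation}
\label{forbidden}
w\in\fr,\quad 0<|w|\le\epsilon,\quad u^iw=w\text{ for some }i\quad\Longrightarrow\quad\Omega e^w\cap\Omega=\emptyset .
\end{equation}

Take a chart $\Theta$ meeting $\Omega'$ in positive measure, and let $\Omega'_r=\{v:\Theta(r,v)\in\Omega'\}$. These sets have positive
Lebesgue measure for a set of $r$ of positive $\tau$-measure. Since $\tau$ has no atoms, Lusin's theorem gives $\rho_j\to\rho$, with
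$\rho_j\neq\rho$, such that $\Omega'_{\rho_j}\to\Omega'_\rho$ in measure and $\Omega'_\rho$ has positive measure. By the implicit function
theorem, each point in a compact part of the plaque of $\rho$ can be moved to the plaque of $\rho_j$ by some $e^r$, with $r\in\fr$ nonzero
and uniformly small. The resulting maps between plaques tend to the identity in the $C^1$ topology. So for large $j$ we find
$$x_j\in\Omega',\qquad y_j=x_je^{r_j}\in\Omega',\qquad 0\ne r_j\in\fr,\qquad r_j\to0 .$$

By (\ref{forbidden}), $u=u^1$ does not fix $r_j$ for large $j$. The times $T_j$ given by (b) tend to infinity. By (a) and (b) there is
$t_j\in[0,T_j]$ such that $u_{t_j}x_j$ and $u_{t_j}y_j$ lie in $\Omega$ and $\lambda\epsilon\le|u_{t_j}r_j|\le\epsilon$. Along a subsequence,
$u_{t_j}r_j$ converges to a nonzero $w\in\fr$, and $\Omega e^w$ meets $\Omega$. The derivative bound in (b) shows that $u$ fixes $w$. This
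contradicts (\ref{forbidden}), and proves the claim.

The leaves of maximal measure are finite in number and are permuted by $G$, so they carry $\mu$. On their union $\mu$ is a smooth
multiple of a constant density. Since $G$ acts on $\ff$ with determinant one, the multiple is an invariant function, and so is constant.
In a chart $\Theta$, the plaques of these leaves therefore have mass bounded below, and there are only finitely many of them. So the union
of these leaves is closed and embedded, and it equals $Y$.

Now let $\Delta=\Gamma$. The suspension $\bar X=G\times_\Gamma X$ is a framed $G$-manifold with module $V\oplus\fg$. Here $\fg$ gives the
generators of the action, and the field of $v\in V$ at $[g,x]$ is the image of $\widehat{g\inv v}(x)$ under $x\mapsto[g,x]$. The suspended
measure $\bar\mu$ is ergodic, $\supp\bar\mu=G\times_\Gamma Y$, and $\ff_{\bar\mu}=\ff_\mu\oplus\fg$. The theorem for $\bar\mu$ gives the
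assertions about $Y$ and $\mu$. There are finitely many components because each has positive measure and $\mu$ is ergodic.
\end{proof}

For $s\in V^G$, the partially defined map $e^s$ commutes with $\Delta$. Let $Ye^{V^G}$ be the invariant set of all points $ye^s$ with $y\in Y$
and $s\in V^G$. The next statement is an analogue of a theorem of Mozes and Shah \cite{MS}.

\begin{proposition}
\label{proposition:near}
With $\mu$ and $Y$ as above, every ergodic measure $\mu'$ sufficiently close to $\mu$ in the weak topology is carried by $Ye^{V^G}$.
\end{proposition}

\begin{proof}
By suspending we may assume that $\Delta=G$. Choose relatively compact open sets $Y_1,Y_2\subset Y$ with $\overline{Y_1}\subset Y_2$ and
$\mu(Y_1)>1-\eta$. Choose $\epsilon>0$ so small that $(y,r)\mapsto ye^r$ is an open embedding of $Y_2\times\{r\in\fr:|r|<2\epsilon\}$, and that
every point of $Y$ of the form $ye^re^{r'}$, with $y\in Y_1$ and $|r|,|r'|\le\epsilon$, lies in $Y_2$. The open set
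$$\Omega=\{ye^r:y\in Y_1,\ r\in\fr,\ |r|<\lambda\epsilon\}$$
has $\mu'(\Omega)>1-\eta$ when $\mu'$ is close to $\mu$. Let $\Omega'$ be given by (a) for $\mu'$, and let $x=ye^r\in\Omega'$.

If some $u=u^i$ did not fix $r$, there would be $t$ with $u_tx\in\Omega$ and $\lambda\epsilon\le|u_tr|\le\epsilon$. Then
$u_ty=(u_tx)e^{-u_tr}$ lies in $Y_2$, and the expression $u_tx=(u_ty)e^{u_tr}$ contradicts $u_tx\in\Omega$. So $r\in V^G$. Thus $Ye^{V^G}$ has
positive $\mu'$-measure, and hence full measure.
\end{proof}

\begin{lemma}
\label{lemma:translate}
Let $s\in V^G$, and suppose that $ye^s$ is defined for some $y\in Y$. Then it is defined for $\mu$-almost every $y$, and
$\mu_s=(e^s)_*\mu$ is an ergodic measure. In the given framing, the differential of $\Psi(y,s)=ye^s$ has the form
$$(v,\sigma)\mapsto A_sv+B_s\sigma\qquad(v\in\ff_\mu,\ \sigma\in V^G),$$
where $A_s:\ff_\mu\to V$ is an injective map of modules, $B_s$ takes values in $V^G$, and neither depends on $y$. Moreover
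$\ff_{\mu_s}=A_s\ff_\mu$, and $\mu_s\to\mu$ as $s\to0$.
\end{lemma}

\begin{proof}
The domain of $e^s$ in $Y$ is open, invariant and nonempty, so it is conull. For fixed $s$, the differential of $\Psi$ is a continuous
equivariant map from this domain to $\Hom(\ff_\mu\oplus V^G,V)$. By Lemma \ref{lemma:borel} it is constant and $G$-fixed. The image of the domain
under $e^s$ is a conull submanifold of $\supp\mu_s$, so it is open in $\supp\mu_s$ by Theorem \ref{theorem:ratner}. This identifies $\ff_{\mu_s}$.
The last assertion follows from bounded convergence.
\end{proof}

\section{An Application of Cocycle Superrigidity}
\label{section:superrigidity}

We return to the frame bundle $P$, and assume condition (1) of Theorem \ref{theorem:main}. We use Zimmer's theorem \cite{Z1} in the following form
\cite[Theorems 1.4 and 1.5]{FMa}.

\begin{theorem}
\label{theorem:superrigidity}
{\bf (Zimmer, Fisher--Margulis)} Let $G_0$, or a lattice in $G_0$, act ergodically on a standard probability space, preserving the measure. Let $\alpha$ be a
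Borel cocycle with values in a real algebraic group, bounded over compact subsets of the acting group. Then $\alpha$ is cohomologous to a cocycle
$\pi(\gamma)c(\gamma,x)$, where $\pi$ is a continuous homomorphism of $G_0$ and $c$ takes values in a compact group centralizing $\pi(G_0)$.
\end{theorem}

\begin{lemma}
\label{lemma:lift}
\begin{enumerate}
\item There is an invariant Lebesgue null set $M_0\subset M$ such that every ergodic measure on $M\setminus M_0$ is the image of an ergodic measure for
some twisted action on $P$.
\item Let $m$ be a finite measure on $P$, invariant under a twisted action. Then almost every conditional measure of $m$ on the fibers of $P\to M$ is
carried by one $C$-orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $G=G_0$, and let $\nu$ be an ergodic measure on $M$. A Borel section of $P$ with relatively compact image gives a cocycle into $D^k$ to which
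Theorem \ref{theorem:superrigidity} applies. By the Levi--Malcev theorem we may conjugate $\pi$ into $GL_n(\R)$. We obtain a measurable section $\sigma$ with
$\gamma\cdot\sigma(x)=\sigma(\gamma x)c(\gamma,x)$, where $c$ takes values in a compact group $K_0<C$. The average of $\sigma_*\nu$ over $K_0$ is invariant. Almost
every one of its ergodic components projects to $\nu$.

In general let $N$ be the finite central kernel of $\Delta\to G_0$. Let $M_0$ be the union of the fixed sets of those elements of $N$ which act nontrivially. It is a
finite union of proper submanifolds. Off $M_0$, the map $P/N\to M/N$ is a principal $D^k$-bundle. We apply the same argument to the action of $\Delta/N$ on it, and
lift the resulting measure to $P$. This proves (1).

For (2), the relatively independent self-joining of $m$ is an invariant measure on $P\times_MP$. The map $(p,pb)\mapsto b$ sends it to a finite measure on $D^k$ which is
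invariant under conjugation by $\pi(\Delta)$. By Lemma \ref{lemma:borel}, this measure is carried by $C$.
\end{proof}

Let $\mu$ be an ergodic measure for a twisted action. By Lemma \ref{lemma:borel}, $\Phi$ is equal on $\supp\mu$ to a $G$-fixed point. So Lemma \ref{lemma:framing} and
section \ref{section:ratner} apply, and $Y=\supp\mu$ is a closed submanifold of $P$.

If $b\in\ff_\mu\cap\fd^k$, then right translation by $\exp(tb)$ preserves $\mu$, so $b\in\fc$ by Lemma \ref{lemma:lift}(2). Consequently
\begin{equation}
\label{injective}
\text{the projection }V\to\R^n\text{ is injective on }(\ff_\mu)_+ .
\end{equation}
We say that $\mu$ is \emph{full} if $\dim(\ff_\mu)_+=\dim(\R^n)_+$. Equivalently, the projection of $T_pY$ to $M$, read in the frame $p$, contains $(\R^n)_+$. This condition
does not depend on the framing, and it is preserved by $C$. By Lemma \ref{lemma:translate}, $\mu_s$ is full if and only if $\mu$ is.

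\begin{proposition}
\label{proposition:full}
Some twisted action has a full ergodic measure.
\end{proposition}

\begin{proof}
Suppose not. For an ergodic measure $\mu$ with support $Y$, let $R_\mu$ be the projection of $Ye^{V^G}$ to $M$. By Lemma \ref{lemma:translate}, the differential of the composition of
$\Psi$ with this projection takes values in the sum of $(\R^n)^G$ and the projection of $\ff_{\mu_s}$. This is a proper subspace of $\R^n$, so $R_\mu$ is Lebesgue null by Sard's theorem.

There are countably many representations $\pi$ up to conjugacy. For each of them, the ergodic measures on $P$ form a separable metrizable space. By Proposition \ref{proposition:near} and
Lemma \ref{lemma:lift}(1), the union of $M_0$ and countably many of the sets $R_\mu$ therefore carries every ergodic measure on $M$. By ergodic decomposition, every invariant probability
measure on $M$ is singular, contrary to our assumption.
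\end{proof}

Fix $\pi$ as in Proposition \ref{proposition:full}. From now on a \emph{leaf} is the support of a full ergodic measure. Let $Q\subset P$ be the union of the leaves, and let $W$ be its
projection to $M$.

\begin{proposition}
\label{proposition:bundle}
\begin{enumerate}
\item The set $W$ is open and $Q\to W$ is a smooth principal $C$-bundle. If $Y=\supp\mu$ is a leaf and $\fs$ is a complement to $\ff_\mu^G$ in $V^G$, then $\Psi:Y\times\fs\to Q$ is a
local diffeomorphism near $Y\times\{0\}$.
\item Each $p\in Q$ lies in the support of exactly one full ergodic measure $\mu_p$.
\item Near each point of $W$ there are Killing fields $\xi_1,\dots,\xi_d$ whose natural lifts frame the leaves, and on which the densities $\mu_p$ take a value independent of $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p\in Y$. The differential of $\Psi$ at $(p,0)$ is injective on $\ff_\mu\oplus\fs$, with image $(\ff_\mu)_+\oplus V^G$. Since $\mu$ is full, this space projects onto $\R^n$ with kernel $\fc$.
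So $\Psi$ maps a small product neighborhood of $(p,0)$ onto a submanifold $\Sigma\subset Q$ of dimension $n+\dim C$, and $\Sigma\to M$ is a submersion. In particular $W$ is open.

Let $\Sigma'$ be another such submanifold, obtained from a full measure $\mu'$. The measures $\int\mu_s\,ds$ and $\int\mu'_s\,ds$, where the integrals are over small balls, are finite and invariant.
They dominate smooth positive measures on $\Sigma$ and $\Sigma'$. Apply Lemma \ref{lemma:lift}(2) to their sum. Over almost every point in the projections of both $\Sigma$ and $\Sigma'$, the two fibers
lie in a single $C$-orbit. By continuity this holds over every such point. As $Q$ is $C$-invariant, it is a smooth principal $C$-bundle over $W$, and $\Sigma$ is open in $Q$ for reasons of dimension.
This proves (1).

There is a Borel map $q\mapsto m_q$ such that every ergodic measure $m$ satisfies $m_q=m$ for $m$-almost every $q$ \cite{Va}. By Fubini's theorem, $m_q=\mu_s$ for almost every $q=\Psi(y,s)\in\Sigma$,
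and likewise on $\Sigma'$. If $p$ lies in the supports of both $\mu$ and $\mu'$, we may take $\Sigma$ and $\Sigma'$ to be arbitrarily small neighborhoods of $p$ in $Q$. Then $\mu_s=\mu'_{s'}$ for
arbitrarily small $s$ and $s'$, and so $\mu=\mu'$. This proves (2).

Near $p$, the leaf $Y$ is isomorphic to an open set in a Lie group framed by left invariant fields. The right invariant fields give a local framing $\zeta_1,\dots,\zeta_d$ which commutes with the constant
fields. The constant fields preserve $\mu$, so the function $\mu(\zeta_1,\dots,\zeta_d)$ is constant. Extend $\zeta_i$ to $\Sigma$ as $\Psi_*(\zeta_i,0)$. These fields frame the leaves. Since
$\mu_s=(e^s)_*\mu$, the value of $\mu_s$ on them is the same constant.

Let $\theta$ be the $V$-valued form dual to the framing of Lemma \ref{lemma:framing}. By Lemma \ref{lemma:translate}, $\Psi^*\theta=A_s\circ\theta|_Y+B_s\,ds$. So $\zeta_i$ preserves $\theta|_\Sigma$.
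It therefore preserves $\vartheta|_\Sigma$ and commutes with the fundamental fields of $\fc$. After shrinking $\Sigma$, it extends to a $D^k$-invariant field over an open subset of $M$. The Lie derivative of
$\vartheta$ along this extension is equivariant, and it vanishes on vertical vectors and on $T\Sigma$. So it vanishes, and $\zeta_i$ is the natural lift of a vector field $\xi_i$. Since $\Phi$ is constant on
each leaf, $\xi_i$ is a Killing field. Finally $\mu_{pc}=\mu_pc$ for $c\in C$, so the properties in (3) extend from $\Sigma$ to $\Sigma C$.
\end{proof}

\section{The Boundary of the Open Set}
\label{section:boundary}

Fix a Riemannian metric on $M$ and a Euclidean metric on the vector bundle $J^kTM$. The latter gives a $D^k$-invariant Riemannian metric on $P$. Since $M$ is compact, closed balls in $P$ are compact.

For $p\in Q$, let $\delta(p)$ be the density at $p$ of $\mu_p$ with respect to the Riemannian volume of its leaf. This function is $C$-invariant, so we regard it as a smooth positive function on $W$.
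By Proposition \ref{proposition:bundle}(3) and Lemma \ref{lemma:killing}, the tangent spaces to the leaves define a $\nabla$-parallel subbundle of $J^kTM|_W$, and the measures $\mu_p$ define a parallel
density on it. As $\nabla$ and the metric are smooth on the compact manifold $M$, we conclude that
\begin{equation}
\label{logdelta}
d\log\delta\ \text{ is bounded on }W.
\end{equation}

\begin{lemma}
\label{lemma:mass}
For every $\epsilon>0$ there is $c(\epsilon)>0$ such that $\mu_p(B(p,\epsilon))\ge c(\epsilon)\delta(p)$ for all $p\in Q$.
\end{lemma}

\begin{proof}
Consider the curves in $P$ whose velocity, regarded as a section of $J^kTM$ along the projected curve, is $\nabla$-parallel. They are the solutions of a $D^k$-invariant second order equation on $P$. Let
$\Exp_p$ be its exponential map. By invariance and the compactness of $M$, all the maps $\Exp_p$ are $2$-bi-Lipschitz embeddings on balls of some fixed radius.

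Let $Y$ be a leaf. Each vector in $TY$ is a value of the natural lift of a Killing field tangent to $Y$. By Lemma \ref{lemma:killing}, the trajectories of that lift solve the equation. So the corresponding
flow on $TP$ is tangent to $TY$. Since $TY$ is closed in $TP$, it is invariant under this flow. For small $\epsilon$, the map $\Exp_p$ therefore sends the ball of radius $\epsilon/2$ in $T_pY$ into
$Y\cap B(p,\epsilon)$. The image has Riemannian volume at least a constant times $\epsilon^{\dim Y}$. Its points are joined to $p$ by paths of bounded length in $Y$, so by (\ref{logdelta}) the density on it is
at least a constant times $\delta(p)$.
\end{proof}

The group $\Delta$ has property $(T)$ \cite{Z1}. So there are a compact set $S\subset\Delta$ and $\kappa>0$ such that, for every ergodic measure $m$ on any $\Delta$-space and every $\psi\in L^2(m)$,
\begin{equation}
\label{gap}
\Big\|\psi-\int\psi\,dm\Big\|_{L^2(m)}\le\kappa\max_{\gamma\in S}\|\psi\circ\gamma-\psi\|_{L^2(m)} .
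\end{equation}
For continuous $\psi$ with compact support this inequality passes to weak limits, and such $\psi$ are dense in $L^2$. So a probability measure on $P$ which is a weak limit of ergodic measures is ergodic, as
observed by Glasner and Weiss \cite{GW}. We also use (\ref{gap}) to prevent escape of mass.

\begin{lemma}
\label{lemma:tight}
Let $\mu_j$ be ergodic measures on $P$, and suppose that $\mu_j(B(p_j,1))\ge c>0$ for some points $p_j$. After passing to a subsequence, there are $c_j\in C$ such that $\mu_jc_j$ converges weakly to an
ergodic measure and $p_jc_j$ converges in $P$.
\end{lemma}

\begin{proof}
Let $J$ and $\cJ_x$ be the algebras of $k$-jets of functions vanishing at $0\in\R^n$ and at $x\in M$. A frame $p$ at $x$ is the same thing as an algebra isomorphism $J\to\cJ_x$, and $D^k$ is the automorphism
group of $J$. The twisted action extends to the vector bundle $\Hom(J,\cJ)$, where it commutes with composition on the right by the algebra $A=\End_G(J)$. We first normalize the measures by elements of $A$, and then
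replace these by elements of $C$.

Choose a Euclidean metric on $\cJ$, and one on $J$ for which the image of $G$ is closed under transposition. Then $A$ is closed under transposition. We use Hilbert--Schmidt norms. There is $L$ such that
\begin{equation}
\label{distortion}
e^{-L}\|qa\|\le\|q'a\|\le e^L\|qa\|\qquad(a\in A)
\end{equation}
whenever $q'=\gamma\cdot q$ with $\gamma\in S$, and also whenever $q$ and $q'$ are points of $P$ at distance at most $1$. The second case follows from the $D^k$-invariance of the metric and the compactness of $M$.

Let $T_j$ be the orthogonal projection of $p_j^*p_j$ to $A$. It is symmetric, and $\|p_ja\|^2=\tr(a^*T_ja)$ for $a\in A$. Taking for $a$ the spectral projections of $T_j$, we see that $T_j$ is positive definite.
Put $b_j=T_j^{-1/2}\in A$. Then $\|p_jb_ja\|=\|a\|$ for all $a\in A$. Let $m_j=\mu_jb_j$, an ergodic measure on $\Hom(J,\cJ)$, and put
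$$h(q)=\max\big\{\,\big|\log\|qa\|\big|:a\in A,\ \|a\|=1\big\}\in[0,\infty].$$
The sets $\{h\le R\}$ are compact. By (\ref{distortion}), $h$ changes by at most $L$ under elements of $S$, and $m_j\{h\le L\}\ge c$. Applying (\ref{gap}) to $\min(h,R)$ and letting $R\to\infty$ gives
$$\|h\|_{L^2(m_j)}\le L+\kappa L(1+c^{-1/2}).$$
So a subsequence of $m_j$ converges to an invariant probability measure $m$, for which $h$ is finite almost everywhere. By Lemma \ref{lemma:borel}, applied to the Grassmannians of $J$, the kernel of $m$-almost every $q$
is a submodule. An equivariant projection $a$ onto this kernel lies in $A$ and satisfies $qa=0$, so $a=0$. Thus $m$-almost every $q$ is invertible.

For $m_j$-almost every $q$, the subspace $q\inv(\cJ_x^2)$ is the submodule $I_j=b_j\inv(J^2)$. Pass to a subsequence so that $I_j\to I$. By continuity, $q\inv(\cJ_x^2)=I$ for $m$-almost every $q$. A submodule complementary
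to $I$ is complementary to $I_j$ for large $j$. It is therefore the image of an injective module map $\iota:(\R^n)^*\to J$, where $(\R^n)^*\cong J/J^2$ denotes the submodule of linear functions.

Let $O$ be the open set of $q$ for which $q\iota$ induces an isomorphism $(\R^n)^*\to\cJ_x/\cJ_x^2$. Then $m(O)=1$. For $q\in O$, the map $q\iota$ extends uniquely to an algebra isomorphism $J\to\cJ_x$, and this defines a
continuous map $O\to P$. Likewise, for large $j$, the map $b_j\iota$ extends to an automorphism $c_j$ of $J$. It commutes with $G$, so $c_j\in C$. The map $O\to P$ sends $pb_j$ to $pc_j$, and hence $m_j$ to $\mu_jc_j$. So
$\mu_jc_j$ converges to a probability measure on $P$, which is ergodic.

In particular the measures $\mu_jc_j$ are tight. The balls $B(p_jc_j,1)$ have mass at least $c$, so they all meet one compact set. Hence a subsequence of $p_jc_j$ converges.
\end{proof}

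\begin{proposition}
\label{proposition:closed}
We have $W=M$, and every leaf is compact.
\end{proposition}

\begin{proof}
The set $W$ is open and nonempty. If $W\ne M$, there is a path of finite length in $W$ which converges to a point $x\notin W$. By (\ref{logdelta}), $\delta$ is bounded below along this path. Choose $x_j\to x$ on the path and
$p_j\in Q$ above $x_j$, and put $\mu_j=\mu_{p_j}$. By Lemmas \ref{lemma:mass} and \ref{lemma:tight} we may assume, after translating by $C$, that $\mu_j$ converges to an ergodic measure $\mu$ and that $p_j$ converges to a frame $p$
at $x$. By Lemma \ref{lemma:mass}, every closed ball about $p$ has positive $\mu$-measure. So $p\in\supp\mu$.

Apply Lemma \ref{lemma:framing} at $\Phi(p)$. Since $\Phi$ equals $\Phi(p_j)$ on $\supp\mu_j$, the framed open set $X$ contains $\supp\mu_j$ for large $j$. Along a subsequence, the spaces $(\ff_{\mu_j})_+$ converge to a subspace of $V_+$
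of dimension $\dim(\R^n)_+$. The equations $\int\hat v\psi\,d\mu_j=0$ pass to the limit, so this subspace lies in $\ff_\mu$. By (\ref{injective}), $\mu$ is full. Thus $x\in W$, a contradiction.

Now $\delta$ is continuous on $M$, and so it is bounded below. If $Y=\supp\mu$ is a leaf, Lemma \ref{lemma:mass} gives a uniform positive lower bound for the $\mu$-measure of the unit balls centered on $Y$. They all meet one compact set,
so the closed set $Y$ is compact.
\end{proof}

\section{The Classification}
\label{section:classification}

We need one more result, due to Abels \cite{Ab}. If a Lie group $C$ with finitely many components acts smoothly and properly on a manifold $\cB$, and $K<C$ is a maximal compact subgroup, then there is a smooth equivariant map $\cB\to C/K$.

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Assume (1). By Theorem \ref{theorem:ratner} and Proposition \ref{proposition:closed}, the principal $C$-bundle $Q\to M$ is partitioned into leaves which are homogeneous $\Delta$-manifolds. Let $Y=\supp\mu$ be one of them. By compactness
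and Proposition \ref{proposition:bundle}(1), for a small ball $U\subset\fs$ the map $\Psi:Y\times U\to Q$ is an open embedding. It commutes with $\Delta$, and it sends $Y\times\{s\}$ onto the leaf $\supp\mu_s$. These embeddings make the set $\cB$
of leaves into a manifold, and $Q\to\cB$ into an equivariantly locally trivial bundle with compact fibers. The action of $C$ on $Q$ is proper, and therefore so is its action on $\cB$.

The group $C$ is real algebraic, so Abels' theorem applies. Let $B\subset\cB$ and $\hat M\subset Q$ be the preimages of the base point of $C/K$. Then $\hat M$ is a $\Delta$-invariant principal $K$-bundle over $M$, and $\hat M\to B$ is the
restriction of $Q\to\cB$. The isomorphism class of the fiber, as a $\Delta$-manifold, is locally constant on $B$ and invariant under $K$. It is constant because $B/K$, an image of $M$, is connected. This proves (2).

The map $M\to B/K$ is continuous, surjective and invariant. If there is a dense orbit, $B/K$ is a point. If there is an absolutely continuous ergodic measure, it is carried by one fiber of this map, which is the projection of a leaf $Y$. The map
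$Y\to M$ has constant rank, so by Sard's theorem it is a submersion. Its image is open and closed, and again $B/K$ is a point. In either case $M$ is the quotient of a leaf $Y$ by its stabilizer in $K$. This stabilizer acts freely and commutes with
$\Delta$, so it acts affinely. The Killing fields of Proposition \ref{proposition:bundle}(3) span $TM$ at every point, so the given structure is locally homogeneous. This proves the final assertions of the theorem.

Assume (2). A local trivialization $Y\times U$ of $\hat M$ is framed by the constant fields of $Y$ and coordinate fields on $U$. By Lemma \ref{lemma:borel}, the matrix relating two such framings is constant along each fiber and commutes with $G$.
So $T\hat M$ is the pull back of a locally trivial bundle of modules $E\to B$, and the derivative of $\Delta$ is given by the action of $G$ on $E$. For the same reason $K$ acts on $E$, commuting with $G$, and the tangent spaces to the $K$-orbits come
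from a $K$-invariant subbundle of $E^G$.

Choose a $G\times K$-invariant complement $E_1\subset E$ to this subbundle. Patching local $G$-invariant connections and averaging over $K$ gives a $G\times K$-invariant connection on $E_1$. Vector fields on $M$ correspond to $K$-invariant sections of the
pull back of $E_1$. So the pulled back connection descends to a $\Delta$-invariant affine connection on $M$, which we can symmetrize. Since $G$ has no nontrivial characters, a $K$-invariant positive density on $E_1$ descends to a $\Delta$-invariant density on $M$.
This proves (3).

Finally, (3) implies (1) because an affine connection is a rigid $A$-structure.
\end{proof}

\section{The Katok-Lewis Examples and Other Questions}
\label{section:examples}

The classification shows that an ergodic action with an invariant rigid $A$-structure is determined by its measurable isomorphism class.

\begin{corollary}
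\label{corollary:measurable}
For $i=1,2$, let $\Delta$ act on a compact connected manifold $M_i$, preserving a rigid $A$-structure and an absolutely continuous ergodic measure $m_i$. Then every equivariant isomorphism of measure spaces $f:(M_1,m_1)\to(M_2,m_2)$ agrees almost everywhere
with a diffeomorphism.
\end{corollary}

\begin{proof}
Write $M_i=Y_i/K_i$. By ergodicity, $m_i$ is the image of the constant density on $Y_i$. Lift the measure on the graph of $f$ to an ergodic measure $\mu$ on the framed $\Delta$-manifold $Y_1\times Y_2$. By Theorem \ref{theorem:ratner}, $\mu$ is a smooth measure on
a compact submanifold $T$ framed by constant fields. The fundamental fields of $K_i$ are constant, so the projections $q_i:T\to M_i$ have constant rank. They send $\mu$ to $m_i$, so they are surjective submersions.

Since $q_2=f\circ q_1$ almost everywhere, $q_2$ is constant on almost every fiber of $q_1$, and by continuity on every fiber. So $f$ agrees almost everywhere with a smooth map. The same is true of $f\inv$.
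\end{proof}

\begin{corollary}
\label{corollary:surgery}
Let $M_1=Y/K$ be as in Theorem \ref{theorem:main}, and let $\Delta$ act on a compact connected manifold $M_2$, preserving a rigid $A$-structure. Then every equivariant diffeomorphism from a nonempty invariant open subset of $M_1$ onto an open subset of $M_2$ extends
to an equivariant diffeomorphism $M_1\to M_2$.
\end{corollary}

\begin{proof}
The open subset of $M_1$ is conull for the ergodic volume. Push this volume forward to $M_2$ and apply Corollary \ref{corollary:measurable}.
\end{proof}

In the examples of \cite{KL} and \cite{Be}, the complement of a hypersurface is identified with the complement of a submanifold of codimension at least two in $\mathbb T^n$ or $H/\Lambda$. Such an identification cannot extend to a diffeomorphism. So these actions
preserve no rigid $A$-structure, which is the theorem of \cite{BF}. Corollary \ref{corollary:surgery} makes no assumption about what is glued in. For instance, it applies equally to the exotic actions of Fisher and Melnick \cite{FMe}, which are assembled from punctured
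tori, disks and tubes.

These examples show that the rigid structure cannot be omitted from condition (1) of Theorem \ref{theorem:main}. The projective action of $SL_n(\Z)$ shows that the measure cannot be omitted, and the punctured torus shows the same for compactness. The assumption on the rank
of $G$ enters only through Theorem \ref{theorem:superrigidity} and property $(T)$.

We used the non-singularity of the measure only to find one full leaf. Theorem \ref{theorem:ratner} describes every ergodic measure on $P$, but we have proved compactness of the support only for full measures.

\begin{question}
Let $\Delta$ act on a compact manifold, preserving a rigid $A$-structure. Is every ergodic measure supported on a compact locally homogeneous submanifold? Does Theorem \ref{theorem:main} remain true if the measure in (1) is only assumed to have full support?
\end{question}

\end{document}
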